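\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbf{Pr}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\New}{\operatorname{New}}
\newcommand{\prophet}{\operatorname{Prophet}}
\newcommand{\eaopt}{\operatorname{ExAnteOpt}}
\newcommand{\dyn}{\operatorname{DynIP}}
\newcommand{\compratio}{\mathsf{CompRatio}}

\title{Dynamic Item Pricing in Subadditive Prophet Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a seller who offers $m$ items to a sequence of $n$ buyers with independent subadditive valuations and wants to maximize social welfare. General online allocation is constant-competitive in this setting. It has been open whether a mechanism that only posts item prices can be.

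We show that it cannot, even if the prices are {\em dynamic}, personalized and randomized. For any fixed number of copies of each item, and already for i.i.d.\ buyers, the competitive ratio of dynamic item pricing is $O(\log\log\log\log n/\log\log\log n)$. A constant ratio remains impossible when each buyer may choose from a {\em menu} of $2^{o(m)}$ item pricings with entry fees. We also give a dynamic item pricing with ratio $\Omega(1/\log\log n)$ for any number of items. Its ratio becomes a constant once every item has $(\log n)^{\Omega(1)}$ copies.
\end{abstract}

\section{Introduction}

Prophet inequalities measure how much welfare a seller gives up by serving buyers one at a time at posted prices. Think of a garden centre on the first weekend of spring. Customers walk in one after another, each with private values for baskets of plants, and each pays the sum of the price tags on what she takes. If valuations are fractionally subadditive (XOS), tags that are written once and never changed secure half of the optimal expected welfare, as Feldman, Gravin and Lucier \cite{FGL15} showed. The owner does much better if she stocks $k$ copies of each plant and may rewrite the tags between customers. Chawla, Dang, Huang and Wang \cite{CDHW25} proved that she can then secure a $1-O(\sqrt{\log k/k})$ fraction.

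Item prices are attractive because they ask so little of either side. The seller announces one number per item, and the buyer picks her favorite basket without revealing anything else. It is natural to ask how far beyond XOS valuations their guarantees extend.

This paper is about {\bf dynamic item pricing for subadditive buyers}, whose values for bundles are restricted only by the absence of complements. Can a seller who rewrites her item prices at will secure a constant fraction of the optimal welfare from such buyers?

Without the restriction to item prices, the answer is yes. Correa and Cristi \cite{CC23} gave a constant-competitive online algorithm, and the ratio has recently been raised to $1/4$ \cite{KMRS26}. For item prices, D\"utting, Kesselheim and Lucier \cite{DKL20} obtained $\Omega(1/\log\log m)$ and conjectured that a constant is achievable. The question is still listed as open in \cite{MNP26,KMRS26}. It is also mentioned, but not studied, in \cite{CDHW25}.

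\paragraph{Item prices versus bundle prices.} Incentives alone are not the obstacle. Banihashem et al.\ \cite{BHKKO24} turn any online algorithm into a posted price mechanism with no loss in welfare, provided that every bundle may carry its own price. This can take a menu of $2^m$ prices per buyer. Between the two extremes lie {\em two-part tariffs}, which combine an entry fee with item prices, and menus of such tariffs. We ask how large a menu is needed.

\paragraph{The role of adaptivity.} A dynamic seller is far more powerful than a static one. For XOS buyers, static prices are stuck at $1/2$ for every supply \cite{Huang26}, whereas dynamic prices approach $1$. A dynamic seller can withhold items and release them later, learn from earlier purchases, and consult simulated runs of the market. In particular, an instance in which one early buyer ruins the market at a given price vector says little about her, because she will reprice what is left. An impossibility result has to defeat all of these strategies with a single instance.

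\vspace{0.1in}
\noindent
Our results are the following.
\begin{enumerate}
\item No dynamic item pricing is constant-competitive for subadditive buyers. With $n$ i.i.d.\ buyers and $k$ copies of each item, the ratio is $O(\log(k\lambda)/\lambda)$, where $\lambda=\log\log\log n$. This holds even if the seller randomizes, sees the valuations of past buyers, and breaks ties. (Section~\ref{sec:hard})
\item No mechanism that offers each buyer a menu of $2^{o(m)}$ two-part tariffs is constant-competitive. The exponential menu size of \cite{BHKKO24} is therefore necessary. (Appendix~\ref{sec:menus})
\item Dynamic item pricing achieves a ratio of $\Omega\big(1/(1+\log\log n/\log(k+1))\big)$, whatever the number of items. (Section~\ref{sec:positive})
\end{enumerate}
Static and supply-based pricings are special cases of dynamic pricing, so the first result applies to them too, and the conjecture of \cite{DKL20} fails. Our two bounds do not match: for $k=1$, the loss lies between roughly $\log\log\log n$ and $\log\log n$.

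\subsection{Technical challenges and contributions}

Our positive result builds on a device of Chawla et al.\ \cite{CDHW25}: the use of dual prices, recomputed on the remaining supply, to hold each buyer to a scaled-down ex-ante allocation. We combine this device with the telescoping sum of \cite{DKL20} and the rounding theorem of Feige \cite{Feige09}.

Our hard instance has the same cast as the hard instances of \cite{CDHW25}: a crowd of small buyers and a rare large buyer. Their tight example for supply-based pricing places small buyers at the weakest rung of a given price schedule. We do not know the seller's prices, so we place small buyers on every rung of a ladder of values. We then declare a set to be {\em junk} if the large buyer could afford it after a typical run of any mechanism, and we let her value count the junk sets needed to cover her bundle. The task becomes to show that no $d$ junk sets cover all the items.

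The difficulty is that such covers usually exist. The argument of \cite{CC23}, which goes back to Feldman, Fu, Gravin and Lucier \cite{FFGL13}, couples two runs so that each protects the items that the other sells. The two sets of leftovers then cover everything. This coupling is circular, since the offers in each run depend on the buyers in the other.

Our main new ingredient is a small buyer who breaks the circle. She holds a random tag and chooses among many bundles that carry it. Unless the seller guesses the tag, all of these bundles give her nearly the same surplus. Her valuation lets her use a bundle only if its {\em label} lists the higher-level bundles with which her purchase is correlated. She therefore writes the seller's protections into the name of what she buys. A circle of protections would then reveal the tag of a buyer who has not yet arrived, which is very unlikely.

It remains to find an item that all $d$ runs miss. We build it one level at a time, and at each level we make it more likely to be sold in some run. A new step may undo earlier ones. Here we use a geometric ladder, which resembles the price ladder of \cite{CDHW25}: each step is weighted so that it pays for everything it can undo. The weighted total then rises at every level, on any trajectory, and eventually exceeds what the supply allows.

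\subsection{Further related work}

For subadditive buyers, item pricing guarantees improved from $\Omega(1/\log m)$ \cite{FGL15} to $\Omega(\log\log m/\log m)$ \cite{Zhang22} and $\Omega(1/\log\log m)$ \cite{DKL20}. The negative result closest to ours is also in \cite{DKL20}. It shows that their analysis, which uses equal marginal probabilities for all items, cannot be improved. It does not bound the welfare of item pricing itself. For general online allocation, recent work gives efficient algorithms \cite{MNP26,KMRS26}, a single-sample algorithm \cite{CD26}, and a proof that the optimal ratio is below $1/2$ \cite{CZ26}. Sequential two-part tariffs were used for revenue maximization by Cai and Zhao \cite{CZ17}.

Valuations defined by set covers are a standard source of subadditive examples; see \cite{DKL20}. Our labels are reminiscent of digraphs that have no short cycles although every small vertex set is dominated \cite{AHL15}. Our ranking of steps follows the finite injury priority method of computability theory. The extension to menus is a standard direct sum argument from information theory.

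\section{Preliminaries}

\subsection{Instances and benchmarks}

There are $m$ items and $n$ buyers. Item $j$ has $k_j$ copies, and $k=\min_j k_j$. Buyer $i$ draws a valuation $v_i:2^{[m]}\to\mathbb{R}_{\ge0}$ from a known distribution $\D_i$ of finite support, independently of the others. She receives at most one copy of each item. The welfare of an allocation $(S_1,\dots,S_n)$ is $\sum_i v_i(S_i)$.

We write $\prophet$ for the expected welfare of the best feasible allocation in hindsight. We write $\eaopt$ for the maximum of $\sum_i\E[v_i(S_i)]$ over random sets $S_i$, which may depend on $v_i$, subject to $\sum_i\pr[j\in S_i]\le k_j$ for all $j$. Clearly $\eaopt\ge\prophet$.

\subsection{Subadditive valuations}

All valuations are monotone, satisfy $v(\emptyset)=0$, and are subadditive, that is, $v(S\cup T)\le v(S)+v(T)$. Two kinds of function are easily seen to qualify.
\begin{itemize}
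\item Narrow range: any monotone $v$ with $v(\emptyset)=0$ whose values on nonempty sets lie in an interval $[c,2c]$.
\item Truncated cover: $v(S)=\min\{1,\operatorname{cov}(S)/d\}$. Here $\operatorname{cov}(S)\in\{0,1,\dots,\infty\}$ is the least number of members of a fixed family of sets whose union contains $S$.
\end{itemize}

\subsection{Sequential pricing}

Buyers arrive in the order $1,\dots,n$. We consider two classes of mechanisms.
\begin{itemize}
\item {\bf Dynamic item pricing.} Before buyer $i$ arrives, the seller posts a price in $[0,\infty]$ on each item. Sold-out items have price $\infty$. The prices may depend on the instance, on $i$, on all earlier valuations and purchases, and on the seller's coins. The buyer takes a {\em demand set}, meaning a set that maximizes value minus total price. The seller may break ties after seeing $v_i$. We write $\dyn$ for the supremum of the expected welfare over this class.
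\item {\bf Menus of tariffs.} A tariff consists of an entry fee and an item pricing. The seller offers each buyer at most $b$ tariffs, chosen with the same information as above. The buyer selects one, pays its fee, and takes a demand set under its item prices. Walking away counts as one of the tariffs. A price for a single bundle is the tariff whose item prices are $0$ inside the bundle and $\infty$ outside.
\end{itemize}

\subsection{Competitive ratio}

Let $\compratio(n,k)$ be the infimum of $\dyn/\eaopt$ over all subadditive instances with $n$ buyers and at least $k$ copies of each item. Our negative results hold even against the smaller benchmark $\prophet$.

\section{The competitive ratio of dynamic item pricing}
\label{sec:positive}

We begin with what dynamic prices can achieve.

\begin{theorem}\label{thm:positive}
For $n\ge2$ and $k\ge1$, let $\Lambda=\lceil\log_{k+1}\log_2 n\rceil$. Then
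\[\compratio(n,k)\ \ge\ \frac{1}{2e(\Lambda+2)}.\]
\end{theorem}

The proof compares $\Lambda+1$ mechanisms. The first $\Lambda$ of them scale down the ex-ante solution by smaller and smaller factors, and the last one hands out disjoint bundles. We need two known tools. The first is the dual pricing lemma of \cite{CDHW25}, which we reprove in Appendix~\ref{sec:deferred}.

\begin{lemma}[\cite{CDHW25}]\label{lem:dual}
Fix a buyer, a set $R$ of available items, and caps $y_j\ge0$ for $j\in R$. Consider all randomized rules that map her valuation to a subset of $R$ and allocate each $j$ with probability at most $y_j$. Some rule of maximum expected value among these is implemented by item prices and a tie-breaking rule.
\end{lemma}

\begin{theorem}[Feige \cite{Feige09}]\label{thm:feige}
Let $V_1,\dots,V_n$ be subadditive valuations, and let $O_1,\dots,O_n$ be random sets with $\sum_i\pr[j\in O_i]\le1$ for every item $j$. Then there are disjoint sets $O'_1,\dots,O'_n$ with $\sum_iV_i(O'_i)\ge\frac12\sum_i\E[V_i(O_i)]$.
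\end{theorem}

Let $(S_i)$ be an optimal ex-ante solution and put $z_{ij}=\pr[j\in S_i]$. The function $V_i(O)=\E[v_i(S_i\cap O)]$ is a subadditive valuation. Let $f_i(q)$ be the maximum of $\E[V_i(O)]$ over random sets $O$ that contain each item with probability at most $q$, and let $F(q)=\sum_if_i(q)$. The function $F$ is nondecreasing. Taking $O=[m]$ with probability $q$ shows that $F(q)\ge q\cdot\eaopt$.

\begin{lemma}\label{lem:rung}
For $0<q\le1/e$, we have $\dyn\ge F(q)-F\big(q(eq)^k\big)$.
\end{lemma}

\begin{proof}
Let $R_i$ be the set of items available to buyer $i$. Post the prices of Lemma~\ref{lem:dual} for $R_i$ and the caps $qz_{ij}$. Whatever the history, buyer $i$ buys item $j$ with probability at most $qz_{ij}$. A union bound over sets of $k_j$ buyers gives
\[\pr[j\notin R_i]\ \le\ \sum_{|I|=k_j}\ \prod_{i'\in I}qz_{i'j}\ \le\ \frac{(qk_j)^{k_j}}{k_j!}\ \le\ (eq)^{k_j}\ \le\ (eq)^k.\]
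Let $O$ attain $f_i(q)$ and be independent of everything else. The rule that allocates $S_i\cap O\cap R_i$ respects the caps. Hence buyer $i$ receives expected value at least
\[\E[V_i(O\cap R_i)]\ \ge\ \E[V_i(O)]-\E[V_i(O\setminus R_i)]\ \ge\ f_i(q)-f_i\big(q(eq)^k\big).\]
The last step holds because $O\setminus R_i$ contains each item with probability at most $q(eq)^k$. Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Put $q_r=e^{-1}2^{-(k+1)^r}$. Then $q_{r+1}=q_r(eq_r)^k$ and $q_\Lambda\le1/n$. Summing Lemma~\ref{lem:rung} over $0\le r<\Lambda$ gives $F(q_0)\le\Lambda\cdot\dyn+F(1/n)$.

By Theorem~\ref{thm:feige}, there are disjoint sets $O'_i$ with $\sum_iV_i(O'_i)\ge F(1/n)/2$. Offering buyer $i$ the items of $O'_i$ for free, and nothing else, earns at least this much. So $F(1/n)\le2\dyn$. The theorem follows from $F(q_0)\ge\eaopt/(2e)$.
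\end{proof}

\section{Subadditive is Harder than XOS}
\label{sec:hard}

We now show that the ratio must tend to zero as $n$ grows. For XOS buyers it is at least $1/2$ for all $n$.

\begin{theorem}\label{thm:main}
Fix integers $d,k\ge1$, and let $W=4d^2k$, $L=5W^d$ and $a=10dL$. For every $n\ge a^{5^L}$ there is an instance with $n$ i.i.d.\ subadditive buyers and $k$ copies of each item in which all values are at most $1$,
\[\prophet\ \ge\ \frac12\qquad\text{and}\qquad\dyn\ \le\ \frac{3}{2d}.\]
\end{theorem}

Since the buyers are i.i.d., letting the seller choose their order does not help her. The threshold on $n$ satisfies $\log\log\log a^{5^L}=O(d\log(2dk))$, which gives the following.

\begin{corollary}
With $\lambda=\log\log\log n$, we have $\compratio(n,k)=O(\log(k\lambda)/\lambda)$. In particular, the ratio tends to $0$ whenever $k=(\log\log n)^{o(1)}$.
\end{corollary}

We prove Theorem~\ref{thm:main} in four parts. We first construct the items and the small buyers, and then the large buyer. Next we bound the welfare of an arbitrary mechanism. Finally we prove the covering lemma, which bounds the prophet's welfare from below.

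\subsection{Describing the items and the small buyers}

The ladder of values is $w_\ell=a^{5^{\ell-1}}$ for $1\le\ell\le L+1$. Thus $n\ge w_{L+1}$, and
\begin{equation}\label{eq:ladder}
1+\sum_{j<\ell}w_j^2\ \le\ \prod_{j<\ell}w_j^4\ =\ \frac{w_\ell}{a}\qquad\text{for }1\le\ell\le L+1.
\end{equation}
We also set $\theta=n^{-5}$, $B=n^{11}$ and $N=n^3B^L$.

\paragraph{Labels and items.} We define disjoint finite sets $\G_L,\G_{L-1},\dots,\G_1$ in this order. A {\em label} of level $\ell$ is a triple $g=(\ell,o,A)$. Its {\em tag} is $o\in[N]$, and its {\em list} $A=A(g)$ is a set of at most $B$ labels of levels greater than $\ell$. The set $\G_\ell$ consists of all such triples. The {\em descendants} of $g$ are the members of its list, the members of their lists, and so on. A label has at most $B+\dots+B^{L-1}\le B^L$ descendants.

Let $X_\ell$ be the set of all functions from $\G_\ell$ to $[w_\ell^4]$. The set of items is $X=X_1\times\dots\times X_L$, so $m=|X|$ is finite but enormous. We use $\mu$ for the uniform measure on $X$ and on each set of prefixes $X_{<\ell}=X_1\times\dots\times X_{\ell-1}$. The set $X_{<1}$ is a single point. The {\em bundle} of a label $g\in\G_\ell$ is
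\[H_g=\{x\in X: x_\ell(g)=1\},\qquad\text{so that }\mu(H_g)=w_\ell^{-4}.\]
Distinct bundles are independent under $\mu$. We scale prices by $m$: a pricing is a function $p:X\to[0,\infty]$, and a set $S$ costs $p(S)=\frac1m\sum_{x\in S}p(x)$. An item is {\em cheap at level $\ell$} if it lies in
\[C_\ell(p)=\{x:p(x)\le w_\ell/2\}.\]

\paragraph{Influence.} For $f:X\to[0,1]$, $u\in X_{<\ell}$ and $g\in\G_\ell$, define
\[f[u]=\E_\mu[f\mid x_{<\ell}=u],\qquad f[u,g]=\E_\mu[f\mid x_{<\ell}=u,\ x\in H_g],\qquad \Inf_g(f)=\E_{u\sim\mu}\big|f[u,g]-f[u]\big|.\]
Let $\supp(f)=\{g:\Inf_g(f)>\theta\}$, where $g$ ranges over all levels. We identify a set with its indicator function.

\begin{lemma}\label{lem:influence}
(i) Every $f:X\to[0,1]$ has $|\supp(f)|\le B$. (ii) If $g'$ has a greater level than $g$, then $\Inf_{g'}(C\cap H_g)\le\Inf_{g'}(C)$ for every set $C$.
\end{lemma}

\begin{proof}
Fix $\ell$ and $u\in X_{<\ell}$, and write $M=w_\ell^4$. Given $x_{<\ell}=u$, the functions $(M\one_{H_g}-1)/\sqrt{M-1}$ for $g\in\G_\ell$ are orthonormal. Their inner products with $f$ are $(f[u,g]-f[u])/\sqrt{M-1}$. Bessel's inequality gives $\sum_{g\in\G_\ell}(f[u,g]-f[u])^2\le M$. Averaging over $u$ and using Jensen's inequality, we get $\sum_{g\in\G_\ell}\Inf_g(f)^2\le w_\ell^4$. Since $\sum_{\ell\le L}w_\ell^4\le\prod_{\ell\le L}w_\ell^4\le n$, at most $n/\theta^2=B$ labels have influence above $\theta$.

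For (ii), let $g'$ have level $\ell'$. Membership in $H_g$ is determined by the prefix $u\in X_{<\ell'}$. So intersecting $C$ with $H_g$ multiplies $C[u,g']-C[u]$ by $0$ or $1$.
\end{proof}

\paragraph{Small buyers.} Call a pair $(g,T)$ with $g\in\G_\ell$ {\em admissible} if $T\subseteq H_g$ and every label of level greater than $\ell$ in $\supp(T)$ belongs to $A(g)$. The pair $(g,\emptyset)$ is always admissible. The small buyer with level $\ell$ and tag $o$ has $v(\emptyset)=0$ and, for $S\ne\emptyset$,
\[v(S)=w_\ell^{-3}+w_\ell\cdot\max\big\{\mu(T):\ T\subseteq S,\ (g,T)\text{ admissible},\ g\text{ has level }\ell\text{ and tag }o\big\}.\]
This function is monotone, and its nonzero values lie in $[w_\ell^{-3},2w_\ell^{-3}]$. It is therefore subadditive.

The next lemma says that such a buyer takes nearly all the cheap items in one bundle, and that these are a representative sample of all cheap items.

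\begin{lemma}\label{lem:small}
For every pricing $p$ and level $\ell$ there is a set of at most $2B$ {\em stale} tags with the following property. Let $D$ be any demand set at $p$ of the small buyer with level $\ell$ and tag $o$. Then there is an admissible pair $(g,T)$ such that $g$ has level $\ell$ and tag $o$, $T\subseteq D$, and, if $o$ is not stale,
\begin{equation}\label{eq:takes}
\E_{u\sim\mu}\Big[\big(C_\ell(p)[u]-T[u,g]\big)_+\Big]\ \le\ 5\theta.
\end{equation}
\end{lemma}

\begin{proof}
Write $w=w_\ell$ and $C=C_\ell(p)$. Let $s=(1-p/w)_+$, a function from $X$ to $[0,1]$. The stale tags are the tags of the labels in $\supp(s)\cup\supp(C)$. By Lemma~\ref{lem:influence}(i), there are at most $2B$ of them.

We first exhibit one good option for the buyer. Let $P=\{x:p(x)<w\}$, and let $A$ consist of the labels of level greater than $\ell$ in $\supp(P)$. Put $g^*=(\ell,o,A)$ and $T^*=P\cap H_{g^*}$. By Lemma~\ref{lem:influence}, $g^*$ is a label and $(g^*,T^*)$ is admissible.

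We claim that some admissible pair $(g,T)$ of level $\ell$ and tag $o$ has $T\subseteq D$ and
\begin{equation}\label{eq:surplus}
\E_\mu[s\one_T]\ \ge\ \E_\mu[s\one_{H_{g^*}}].
\end{equation}
If $T^*=\emptyset$, the right side is $0$ and we take $(g^*,\emptyset)$. Otherwise, buying $T^*$ gives utility at least $w^{-3}+w\,\E_\mu[s\one_{H_{g^*}}]>0$, so $D\neq\emptyset$. Let $(g,T)$ attain the maximum in the definition of $v(D)$. The utility of $D$ is at most
\[w^{-3}+w\mu(T)-p(T)\ \le\ w^{-3}+w\,\E_\mu[s\one_T].\]
As $D$ is a demand set, \eqref{eq:surplus} follows.

Now suppose that $o$ is not stale. Both $g$ and $g^*$ have tag $o$, so neither lies in $\supp(s)$. Hence $\E_\mu[s\mid H_g]$ and $\E_\mu[s\mid H_{g^*}]$ are both within $\theta$ of $\E_\mu[s]$. Since $T\subseteq H_g$ and $\mu(H_g)=\mu(H_{g^*})$, inequality \eqref{eq:surplus} gives $\E_\mu[s\one_{X\setminus T}\mid H_g]\le2\theta$. On $C$ we have $s\ge1/2$, so $\mu(C\setminus T\mid H_g)\le4\theta$.

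Finally, for every $u\in X_{<\ell}$,
\[\big(C[u]-T[u,g]\big)_+\ \le\ \big|C[u]-C[u,g]\big|+(C\setminus T)[u,g].\]
The first term averages to $\Inf_g(C)\le\theta$. The second averages to $\mu(C\setminus T\mid H_g)\le4\theta$, because $H_g$ is independent of $x_{<\ell}$.
\end{proof}

\subsection{Designing the large buyer}

A {\em record} describes what might happen before the large buyer makes her choice. It consists of a length $t\le n$, pricings $p_1,\dots,p_t$, and a subset of the steps $1,\dots,t-1$ that are called {\em small}. Each small step $i$ comes with a level $\ell_i$ and an admissible pair $(g_i,T_i)$ of that level. The definition does not refer to any mechanism.

The {\em window} $I_\ell$ of a record is the set of its small steps of level $\ell$ that come after all of its small steps of lower levels. By construction,
\begin{equation}\label{eq:windows}
\text{if }\ell<\ell'\text{, then every step of }I_\ell\text{ precedes every step of }I_{\ell'}.
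\end{equation}
A prefix $u\in X_{<\ell}$ is {\em open} under $p$ if $C_\ell(p)[u]\ge1/(2d)$. Let $\New_\ell$ be the set of prefixes in $X_{<\ell}$ that are open under the final pricing $p_t$ but under no $p_i$ with $i\in I_\ell$. A record is {\em regular} if it satisfies four conditions.
\begin{itemize}
\item[(R1)] Every item lies in at most $k$ of the sets $T_i$.
\item[(R2)] Every small step $i$ satisfies \eqref{eq:takes} with $(\ell,p,g,T)=(\ell_i,p_i,g_i,T_i)$.
\item[(R3)] For small steps $i<i'$, no descendant of $g_i$ has the same tag as $g_{i'}$.
\item[(R4)] $\mu(\New_\ell)\le1/w_\ell$ for every level $\ell$.
\end{itemize}
A set $S$ is {\em junk} if $p_t(S)\le1$ for the final pricing $p_t$ of some regular record. The large buyer has the valuation
\[V(S)=\min\{1,\operatorname{cov}(S)/d\},\]
where $\operatorname{cov}(S)$ is the least number of junk sets needed to cover $S$. This valuation is subadditive, and every junk set has value at most $1/d$. The heart of the argument is the following lemma, proved in Section~\ref{sec:cover}.

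\begin{lemma}\label{lem:cover}
No $d$ junk sets cover $X$. Consequently $V(X)=1$.
\end{lemma}

\paragraph{The distribution.} Each buyer is independently large with probability $1/n$. For each $\ell\le L$, she is small of level $\ell$ with probability $w_\ell^2/n$, in which case her tag is uniform in $[N]$. Otherwise her valuation is identically zero. By \eqref{eq:ladder}, these probabilities sum to at most $1$.

\subsection{Bounding the welfare}

Fix a dynamic item pricing and run it. Whenever buyer $i$ is small, apply Lemma~\ref{lem:small} to her purchase to obtain a pair $(g_i,T_i)$, using a fixed rule if there are several. For each $t\le n$, this defines a random record $\mathcal{R}_t$ of length $t$, whose small steps are the small buyers before $t$. The record $\mathcal{R}_t$ includes $p_t$ and is independent of the type of buyer $t$.

\begin{lemma}\label{lem:regular}
$\displaystyle\frac1n\sum_{t=1}^n\pr[\mathcal{R}_t\text{ is not regular}]\ \le\ \frac3n+\frac1{10d}$.
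\end{lemma}

\begin{proof}
Condition (R1) always holds, because $T_i$ is part of buyer $i$'s purchase and each item has $k$ copies.

Given the past, her prices and her level, a small buyer's tag is uniform in $[N]$. So it is stale with probability at most $2B/N$. For each earlier small step $i$, it is the tag of a descendant of $g_i$ with probability at most $B^L/N$. Hence the probability that (R2) or (R3) ever fails is at most $(2nB+n^2B^L)/N\le3/n$.

For (R4), fix $\ell$ and $u\in X_{<\ell}$, and write $\New_\ell(t)$ for the set $\New_\ell$ of $\mathcal{R}_t$. Call $t$ a {\em hit} if $u\in\New_\ell(t)$ and buyer $t$ is small of level $\ell$. Between two hits $t<t'$ there must be a small buyer of a lower level. Otherwise $t$ would lie in the window $I_\ell$ of $\mathcal{R}_{t'}$, with $u$ open under $p_t$, contradicting $u\in\New_\ell(t')$. So the number of hits is at most one plus the number of small buyers of lower levels. Taking expectations and using \eqref{eq:ladder},
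\[\frac{w_\ell^2}{n}\sum_{t=1}^n\pr[u\in\New_\ell(t)]\ \le\ 1+\sum_{j<\ell}w_j^2\ \le\ \frac{w_\ell}{a}.\]
Averaging over $u$ gives $\frac1n\sum_t\E[\mu(\New_\ell(t))]\le1/(aw_\ell)$. By Markov's inequality, (R4) fails at level $\ell$ with probability at most $1/a$ on average over $t$. Summing over the levels gives $L/a=1/(10d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A large buyer appears with probability at least $1-1/e$. The prophet can give her $X$, so Lemma~\ref{lem:cover} yields $\prophet\ge1/2$.

Now consider any dynamic item pricing. The small buyers contribute expected welfare at most
\[\sum_{\ell\le L}w_\ell^2\cdot2w_\ell^{-3}\ \le\ \frac{2L}{a}\ =\ \frac1{5d}.\]
If buyer $t$ is large, she buys a set $S$ with $p_t(S)\le V(S)\le1$. When $\mathcal{R}_t$ is regular, this set is junk and has value at most $1/d$. Otherwise it has value at most $1$. Since her type is independent of $\mathcal{R}_t$, the large buyers contribute at most
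\[\sum_{t=1}^n\frac1n\Big(\frac1d+\pr[\mathcal{R}_t\text{ is not regular}]\Big)\ \le\ \frac1d+\frac3n+\frac1{10d}.\]
As $3/n\le1/(5d)$, the total welfare is at most $3/(2d)$.
\end{proof}

\subsection{Proving the covering lemma}
\label{sec:cover}

Suppose that junk sets $S^1,\dots,S^d$ cover $X$. For each $r$, fix a regular record whose final pricing $p^r$ satisfies $p^r(S^r)\le1$. From now on, a {\em step} is a small step of one of these $d$ records, and steps of different records are regarded as distinct. There are at most $dn$ steps. For a step $\sigma$, let $(g_\sigma,T_\sigma)$ be its admissible pair. Let $C_\sigma$ be the set of items that are cheap at its level under its pricing. By (R1),
\begin{equation}\label{eq:supply}
\text{every item lies in at most $dk$ of the sets $T_\sigma$.}
\end{equation}
We will construct a random item that violates a weighted version of \eqref{eq:supply}.

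\paragraph{Most prefixes were exposed to a small buyer.} Call $u\in X_{<\ell}$ {\em exposed} if $C_\sigma[u]\ge1/(2d)$ for some step $\sigma$ in the window $I_\ell$ of one of the records. We claim that
\begin{equation}\label{eq:exposed}
\mu\big(\{u\in X_{<\ell}:u\text{ is not exposed}\}\big)\ \le\ 5d/w_\ell.
\end{equation}
By (R4), the sets $\New_\ell$ of the $d$ records have total measure at most $d/w_\ell$. Let $u$ be a prefix outside these sets that is not exposed. Then $u$ is open under none of $p^1,\dots,p^d$, so $\sum_rC_\ell(p^r)[u]<1/2$.

Put $Z=\bigcup_r(S^r\setminus C_\ell(p^r))$. Since the sets $S^r$ cover $X$, every item lies in $Z$ or in some $C_\ell(p^r)$. Hence $Z[u]>1/2$. On the other hand, $p^r(S^r)\le1$ implies $\mu(S^r\setminus C_\ell(p^r))\le2/w_\ell$, so $\mu(Z)\le2d/w_\ell$. By Markov's inequality, the prefixes with $Z[u]>1/2$ have measure at most $4d/w_\ell$. This proves \eqref{eq:exposed}.

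\paragraph{A random item.} We draw $y=(y_1,\dots,y_L)$ one level at a time. If $y_{<\ell}$ is exposed, we call level $\ell$ {\em active}. We then choose, by a fixed rule, a step $\sigma_\ell$ that witnesses this, and we draw $y_\ell$ uniformly subject to $y_\ell(g_{\sigma_\ell})=1$. If $y_{<\ell}$ is not exposed, we draw $y_\ell$ uniformly from $X_\ell$. The steps chosen at different levels are distinct, since their levels differ.

Level $j$ multiplies probabilities by at most $w_j^4$. So by \eqref{eq:ladder},
\begin{equation}\label{eq:density}
\pr[y_{<\ell}=u]\ \le\ \frac{w_\ell}{a}\,\mu(u)\qquad\text{for all }u\in X_{<\ell}.
\end{equation}
Together with \eqref{eq:exposed}, this shows that each level is active with probability at least $1-5d/a\ge1/2$.

\paragraph{Ranks.} For active levels $j<\ell$, write $j\to\ell$ if $g_{\sigma_\ell}\in A(g_{\sigma_j})$. The {\em rank} $h_\ell$ of an active level $\ell$ is the number of arrows in the longest chain $j_0\to j_1\to\dots\to\ell$. It is determined by $y_{<\ell}$, and $j\to\ell$ implies $h_j\le h_\ell-1$.

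Every rank is at most $d-1$. Indeed, a chain with $d$ arrows has $d+1$ levels, so it contains two levels $j<j'$ whose steps belong to the same record. The label $g_{\sigma_{j'}}$ is then a descendant of $g_{\sigma_j}$. By \eqref{eq:windows}, the step $\sigma_{j'}$ comes after $\sigma_j$ in that record. This contradicts (R3).

\paragraph{The potential.} We give a step of rank $h$ the weight $W^h$. Let $\Phi_0=0$ and
\[\Phi_\ell=\sum_{j\le\ell,\ j\text{ active}}W^{h_j}\,T_{\sigma_j}[y_{\le\ell}],\]
where for $\ell=L$ the bracket is simply the indicator of $y\in T_{\sigma_j}$. By \eqref{eq:supply} and the bound on ranks,
\begin{equation}\label{eq:cap}
\Phi_L\ \le\ dk\,W^{d-1}\ =\ \frac{W^d}{4d}.
\end{equation}
We show that $\E[\Phi_\ell-\Phi_{\ell-1}]\ge1/(16d)$ for every $\ell$.

Condition on $y_{<\ell}=u$. If level $\ell$ is not active, then $y_\ell$ is uniform and the expected change is $0$. If it is active, write $\sigma=\sigma_\ell$, $g=g_\sigma$ and $h=h_\ell$. The expected change is
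\[W^h\,T_\sigma[u,g]+\sum_{j<\ell,\ j\text{ active}}W^{h_j}\big(T_{\sigma_j}[u,g]-T_{\sigma_j}[u]\big).\]
We bound its terms in three groups.
\begin{itemize}
\item The new term is at least $W^h/(2d)-W^{d-1}\big(C_\sigma[u]-T_\sigma[u,g]\big)_+$, because $C_\sigma[u]\ge1/(2d)$.
\item The terms with $j\to\ell$ have weight at most $W^{h-1}$. By \eqref{eq:supply}, $\sum_jT_{\sigma_j}[u]\le dk$. So together they lose at most $dk\,W^{h-1}=W^h/(4d)$.
\item Each remaining term has $g\notin A(g_{\sigma_j})$ and loses at most $W^{d-1}\big|T_{\sigma_j}[u,g]-T_{\sigma_j}[u]\big|$.
\end{itemize}
Thus the new step pays twice over for all the steps whose lists contain its label. At an active level, the expected change is at least $1/(4d)-W^{d-1}e_\ell(u)$, where
\[e_\ell(u)=\sum_\sigma\big(C_\sigma[u]-T_\sigma[u,g_\sigma]\big)_++\sum_{\sigma,\tau}\big|T_\tau[u,g_\sigma]-T_\tau[u]\big|.\]
Here $\sigma$ ranges over all steps of level $\ell$, and $\tau$ ranges over all steps of lower levels with $g_\sigma\notin A(g_\tau)$. These ranges do not depend on $u$.

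Under $u\sim\mu$, each term of the first sum has mean at most $5\theta$, by (R2). Each term of the second has mean $\Inf_{g_\sigma}(T_\tau)$, which is at most $\theta$ because $(g_\tau,T_\tau)$ is admissible. Hence $\E_{u\sim\mu}[e_\ell(u)]\le6\theta(dn)^2$. Using \eqref{eq:density}, $w_\ell/a\le n$ and $W^{d-1}\le L$, we obtain
\[W^{d-1}\,\E[e_\ell(y_{<\ell})]\ \le\ L\cdot n\cdot6\theta d^2n^2\ =\ \frac{6d^2L}{n^2}\ \le\ \frac1{16d},\]
where the last inequality holds because $n\ge(10dL)^5$. Since level $\ell$ is active with probability at least $1/2$,
\[\E[\Phi_\ell-\Phi_{\ell-1}]\ \ge\ \frac12\cdot\frac1{4d}-\frac1{16d}\ =\ \frac1{16d}.\]
Summing over the $L=5W^d$ levels gives $\E[\Phi_L]\ge5W^d/(16d)$, which contradicts \eqref{eq:cap}. This proves Lemma~\ref{lem:cover}, and with it Theorem~\ref{thm:main}. \hfill$\square$

\appendix

\section{The competitive ratio of menus of tariffs}
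\label{sec:menus}

The instance of Section~\ref{sec:hard} is easy for a seller who can charge an entry fee, since a fee of $1/2$ turns away every small buyer. We now show that this advantage disappears when many copies of the instance are run side by side.

\begin{theorem}\label{thm:menus}
For all integers $d,k\ge1$ there is a constant $\gamma>0$ with the following property. For infinitely many $m$, there is an instance with $m$ items, $k$ copies of each, and i.i.d.\ subadditive buyers, on which every mechanism with menus of at most $e^{\gamma m}$ tariffs has expected welfare at most $(4/d)\cdot\prophet$.
\end{theorem}

The idea is that choosing from such a menu reveals almost nothing about the buyer's valuation in a typical copy of the instance.

\begin{proof}
Take the instance of Theorem~\ref{thm:main}, with item set $X$, $n$ buyers and valuation distribution $\D$. Form $Q$ disjoint {\em markets} $X^1,\dots,X^Q$, each a copy of $X$, so that $m=Q|X|$. Buyer $i$ draws $v_i^1,\dots,v_i^Q$ independently from $\D$, and her valuation is $v_i(S)=\sum_qv_i^q(S\cap X^q)$. This is subadditive, and $\prophet\ge Q/2$. Put $\gamma=1/(2d^2n^4|X|)$, and consider a mechanism with menus of size at most $b$, where $\ln b\le\gamma m=Q/(2d^2n^4)$.

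Let $\mathcal{H}_i$ be the history before buyer $i$ acts, including the menu offered to her. Let $J_i\in[b]$ be the tariff she selects. Given $\mathcal{H}_i$, the components $v_i^q$ are independent, so the mutual informations satisfy
\[\sum_qI(J_i;v_i^q\mid\mathcal{H}_i)\ \le\ I(J_i;v_i^1,\dots,v_i^Q\mid\mathcal{H}_i)\ \le\ \ln b.\]
Let $\delta_{iq}$ be the expected total variation distance between the law of $(J_i,v_i^q)$ given $\mathcal{H}_i$ and the product of its two marginals. The inequalities of Pinsker, Jensen and Cauchy--Schwarz give
\[\sum_q\delta_{iq}\ \le\ \sqrt{Q\ln b/2}\ \le\ \frac{Q}{2dn^2}.\]

Fix a market $q$. We define a dynamic item pricing for this market alone, which maintains a simulated history of the whole mechanism. At step $i$, it draws $J_i$ from its law given the simulated history and posts the item prices of that tariff on $X^q$. It then sees the valuation $v_i^q$. It draws the buyer's other components and her purchase from their true law given $(\mathcal{H}_i,J_i,v_i^q)$. Values and item prices both add up across markets, so the part of this purchase in $X^q$ is a demand set for $v_i^q$. The seller breaks ties in its favor. If the pair $(J_i,v_i^q)$ has probability zero given $\mathcal{H}_i$, she lets the buyer take any demand set and sells nothing afterwards.

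By Theorem~\ref{thm:main}, this pricing has expected welfare at most $3/(2d)$. Given the same history, a simulated step differs from a true step only in that $J_i$ and $v_i^q$ are drawn independently. Coupling the two processes step by step, we can make them agree throughout except with probability at most $\sum_i\delta_{iq}$. The welfare in one market never exceeds $n$. Hence the true mechanism has expected welfare at most $3/(2d)+n\sum_i\delta_{iq}$ in market $q$. Summing over the markets, its expected welfare is at most
\[\frac{3Q}{2d}+n^2\cdot\frac{Q}{2dn^2}\ =\ \frac{2Q}{d}\ \le\ \frac4d\cdot\prophet.\qedhere\]
\end{proof}

\section{Deferred proof from Section~\ref{sec:positive}}
\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Let $\pi_v$ be the probability of valuation $v$. A rule is given by the probabilities $\xi_{v,S}\ge0$ of allocating $S\subseteq R$ to a buyer with valuation $v$. An optimal rule solves the linear program
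\[\max\ \sum_{v,S}\pi_v\,\xi_{v,S}\,v(S)\quad\text{subject to}\quad\sum_S\xi_{v,S}=1\ \text{ for all }v,\qquad\sum_v\sum_{S\ni j}\pi_v\,\xi_{v,S}\le y_j\ \text{ for all }j\in R.\]
This program is bounded, and it is feasible because the empty set is allowed. Let $\xi$ be an optimal solution, and let $p_j\ge0$ be optimal dual variables for the caps. By dual feasibility and complementary slackness, $\xi_{v,S}>0$ only if $S$ maximizes $v(S)-\sum_{j\in S}p_j$ over subsets of $R$. Post the prices $p_j$ on $R$ and $\infty$ elsewhere. When the valuation is $v$, break ties by drawing $S$ with probability $\xi_{v,S}$. This implements $\xi$.
\end{proof}

\end{document}
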